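\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}
\setenumerate[0]{label=(\alph*)}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\poly}{\mathrm{poly}}

\title{Clearing a Gross Substitutes Market with a Near-Linear Number of Bids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study how much bidders must say in order to reach a Walrasian equilibrium. There are $m$ items and $n$ bidders, each with a private gross substitutes valuation that takes integer values of at most $M$. In every round, each bidder may raise a hand, and everyone learns a single bit: whether any hand was raised. For bipartite matching, that is, for unit-demand bidders, Blikstad, van den Brand, Efron, Mukhopadhyay, and Nanongkai \cite{BBEMN22} showed that $\tilde O(m)$ rounds suffice. For general gross substitutes, the method of Paes Leme and Wong \cite{PW17} uses $\tilde O(m^2)$ bits of feedback, even when the demands of the bidders are added up for free.

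We give a zero-error randomized protocol that finds an optimal allocation and exact Walrasian prices in $O(m\log^7(mnM))$ expected rounds. Describing the allocation already takes $m\log n$ bits, so this is optimal up to polylogarithmic factors for every number of bidders. The main tool is an exchange lemma. It writes the difference between any two bundles as a combination of one-for-one swaps that is accurate, up to a polylogarithmic factor, at all prices simultaneously.
\end{abstract}

\section{Introduction}

In a combinatorial auction, the goal is to divide a set $[m]$ of items among $n\geq 2$ bidders, where only bidder $i$ knows its valuation $v_i:2^{[m]}\to\{0,\dots,M\}$. Valuations are monotone and satisfy $v_i(\emptyset)=0$. An \emph{allocation} is a partition $A=(A_1,\dots,A_n)$ of the items, and it is \emph{optimal} if it maximizes the welfare $\sum_i v_i(A_i)$. At prices $y\in\R^m$, bidder $i$ \emph{demands} the bundles $S$ that maximize $v_i(S)-y(S)$, where $y(S)=\sum_{j\in S}y_j$. The pair $(A,y)$ is a \emph{Walrasian equilibrium} if every bidder $i$ demands $A_i$ at $y$.

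We consider the standard class of valuations for which an equilibrium always exists \cite{KC82,GS99}. A valuation is \emph{gross substitutes} if, whenever $S$ is demanded at $y$ and $y'\geq y$, some bundle demanded at $y'$ contains all items of $S$ whose price did not change. Unit-demand valuations and weighted matroid rank functions are examples. Such a valuation may take exponentially many bits to describe, while an equilibrium takes only $O(m\log(nM))$ bits. We ask whether an equilibrium can be \emph{found} with about as many bits as it takes to write it down.

We work in the \emph{OR model}. In each round, every bidder computes one bit from its valuation, its private coins, and the outcomes of earlier rounds. The OR of these $n$ bits is then announced. The output must be determined by the announced bits, and local computation is free. This is the single-hop beeping model of distributed computing \cite{CK10}, and it extends the OR-query model for bipartite matching \cite{Nisan21,BBEMN22} to general valuations. It also describes an open outcry auction, in which a bidder with nothing to say stays silent.

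Nisan and Segal \cite{NS06} showed that polynomial communication suffices for gross substitutes. Dobzinski, Nisan, and Oren \cite{DNO14} showed that this requires interaction, even for two bidders. Paes Leme and Wong \cite{PW17} find Walrasian prices with $\tilde O(m)$ queries to the aggregate demand of the market. Each answer is a vector of length $m$, so their method receives $\tilde O(m^2)$ bits. They also give an algorithm with $\tilde O(nm+m^3)$ value queries. Here and below, $\tilde O$ hides factors polylogarithmic in $mnM$. A near-linear bound is known for bipartite matching and its weighted variants \cite{BBEMN22}. Our main theorem gives such a bound for the whole class.

\begin{theorem}\label{thm:main}
There is a randomized protocol in the OR model that, for any $n$ gross substitutes bidders with integer values of at most $M$ on $m$ items, always outputs a Walrasian equilibrium, and hence an optimal allocation. Its expected number of rounds is $O(m\log^7(mnM))$.
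\end{theorem}

Each of the $n^m$ allocations is the unique optimum for some additive valuations with item values in $\{0,1\}$. So for $M\geq m$, every protocol needs $\Omega(m\log n)$ expected rounds, and Theorem~\ref{thm:main} determines the complexity of the problem up to polylogarithmic factors. With matroid rank functions as valuations, it solves matroid union in $\tilde O(m)$ rounds when each of $n$ players holds one matroid. For $n=2$ this is the matroid intersection game studied in \cite{Harvey08,BMNT23}.

Some limitations remain. First, the protocol is randomized, and it makes no attempt at efficient local computation or at incentive compatibility. Second, in the ordinary blackboard model a bidder must spend a bit to say that it has no bid, so simulating our protocol there costs a factor of $n$. In particular, Theorem~\ref{thm:main} does not answer the question of \cite{DNO14,Nisan21} on the number of demand queries needed for bipartite matching.

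\section{High-Level Overview}

\subsection{Previous Techniques}

Walrasian prices minimize a convex function of $m$ variables, whose subgradient is supply minus demand. A cutting plane method therefore needs only $\tilde O(m)$ steps \cite{PW17}. The difficulty is that each step asks for an entire demand vector.

For bipartite matching, \cite{BBEMN22} avoid this cost because a single edge gives a constraint on two coordinates that every dual solution must satisfy. One violated edge is then enough to cut the search space. A general bidder has no such constraint to offer. Suppose it holds a tentative bundle $B$ and, at the current prices, would like to trade an item $u\in B$ for an item $v$. The value of this trade depends on the rest of $B$. Unless $B$ is exactly right, the trade says little about the equilibrium prices of $u$ and $v$. A valid constraint comes from comparing whole bundles, and these may differ in $\Omega(m)$ items.

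\subsection{Our Contribution: Bidding with Single Swaps}

\paragraph{An exchange lemma.} The \emph{slack} of a bundle at prices $y$ is the utility that the bidder loses by taking it in place of a demanded bundle. We show that the difference between any two bundles $B$ and $D$ is a nonnegative combination of swaps, each with a quoted price difference. At \emph{every} price vector, the total error of the quotes is at most a polylogarithmic multiple of the slacks of $B$ and $D$. Thus a bidder can produce quotes that are accurate at the equilibrium without knowing where the equilibrium is.

\paragraph{The auction.} Each bidder keeps a reference bundle, and there is a public log-concave distribution on prices. A bidder compares its reference with its demand at the mean of this distribution. Occasionally it bids one random swap from the exchange lemma, so that the bids form an unbiased estimate of the change in demand. A bid has two effects. It tilts the distribution in the direction of the swap, and it pulls the distribution towards the quote. The pull pays for the variance of the tilt, and leaves over enough to bound the number of bids. The pull also introduces a bias, but the exchange lemma bounds this bias by a small fraction of the slack. After $\tilde O(m)$ bids in total, the bidders adopt new references, which halves our bound on their total slack at the equilibrium.

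\paragraph{Sources of the techniques.} The distribution is updated by continuous exponential weights (see \cite{Cover91,HAK07}). Estimating a gradient relative to a reference that is refreshed in phases is the variance reduction idea of Johnson and Zhang \cite{JZ13}. The exchange lemma uses the induction on random functions from Razborov's theorem on submodular complexity measures \cite{Razborov92}, together with the usual hierarchical bound on transportation cost \cite{Charikar02,IT03}. Razborov's argument needs a family of sets \emph{and their complements} to have small value, and we have no control over the complements. We get around this by running his induction around a random sum of the sets.

\section{Preliminaries}

\paragraph{Notation.} Let $L=\log(mnM)$. Since $M$ is only an upper bound, we assume that it exceeds a large absolute constant. Let $R=2M$ and $Q=[0,R]^m$. We add a dummy item $0$ whose price is $y_0=0$, and we put $V=\{0,\dots,m\}$. Adding or dropping item $0$ does nothing. For a bundle $S$ and prices $y$, define
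\[
F_i(y)=\max_{S'\subseteq[m]}\big(v_i(S')-y(S')\big),\qquad s_i(S,y)=F_i(y)-v_i(S)+y(S)\geq 0 .
\]
A \emph{profile} $B=(B_1,\dots,B_n)$ is a list of bundles, which may overlap. Its slack is $s(B,y)=\sum_i s_i(B_i,y)$. Let $F(y)=y([m])+\sum_iF_i(y)$, and let $\OPT\leq mM$ be the optimal welfare. For every profile $D$,
\begin{equation}\label{eq:lagrange}
F(y)-s(D,y)=y([m])-\sum_i y(D_i)+\sum_i v_i(D_i).
\end{equation}
Taking $D$ to be an optimal allocation gives $F(y)\geq\OPT$ for all $y$. It follows that in a Walrasian equilibrium $(A,y)$, the allocation $A$ is optimal and $F(y)=\OPT$.

We use the following known facts. They rest on the equivalence between gross substitutes and M$^\natural$-concavity \cite{FY03}. Part (c) says that the conjugate of an M$^\natural$-concave function is L$^\natural$-convex.

\begin{lemma}[\cite{KC82,GS99,FY03,Murota03}]\label{lem:gs}
Gross substitutes valuations have the following properties.
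\begin{enumerate}
\item For every optimal allocation $A$ there is $y\in\{0,\dots,M\}^m$ such that $(A,y)$ is a Walrasian equilibrium.
\item A bundle that is not demanded at $y$ can be strictly improved by dropping at most one item and adding at most one item.
\item The function $f(y_0,\dots,y_m)=F_i(y_1-y_0,\dots,y_m-y_0)$ is submodular on $\Z^V$. That is, $f(y\vee y')+f(y\wedge y')\leq f(y)+f(y')$, where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum.
\item The sum of a gross substitutes valuation and an additive function is gross substitutes.
\end{enumerate}
\end{lemma}

All communication goes through one standard primitive.

\begin{observation}\label{obs:min}
Suppose that each bidder holds a set of $b$-bit strings. In $b+1$ rounds, everyone can learn the smallest string held by any bidder, or learn that there is none. The first round asks whether anyone holds a string. Each later round asks whether anyone holds a string that begins with the prefix found so far, followed by $0$.
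\end{observation}

We reduce Theorem~\ref{thm:main} to the task of finding the allocation in a market without ties.

\begin{definition}
A Walrasian equilibrium $(A,y^*)$ is \emph{strict} if $y^*\in\{0,\dots,M\}^m$ and $s_i(S,y^*)\geq1$ for all $i$ and all $S\neq A_i$.
\end{definition}

\begin{theorem}\label{thm:auction}
There is a protocol \textsc{Swap-Auction}() that outputs a profile after $O(mL^7)$ expected rounds in every gross substitutes market. If the market has a strict equilibrium $(A,y^*)$, then the output is $A$ with probability at least $3/4$.
\end{theorem}

The reduction needs two more lemmas, which we prove in Appendix~\ref{sec:missing}. The first combines the isolation lemma \cite{MVV87} with the robust prices of \cite{PW17}. The second is the cutting plane argument of \cite{BBEMN22}, which applies once the allocation is known exactly.

\begin{lemma}\label{lem:perturb}
Let $r_{ij}$ be independent and uniform in $\{1,\dots,2nm\}$, and define
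\[
v_i'(S)=2m\Big(4nm^2\,v_i(S)+\sum_{j\in S}r_{ij}\Big).
\]
These valuations are gross substitutes, and their values are at most $M'=12nm^3M$. With probability at least $1/2$, they have a strict equilibrium whose allocation is optimal for $v_1,\dots,v_n$.
\end{lemma}

\begin{lemma}\label{lem:prices}
There is a deterministic protocol \textsc{Find-Prices}($A$) that takes a public allocation $A$ and runs for $O(mL^2)$ rounds. If $A$ is optimal, it outputs prices $y\geq0$ such that $(A,y)$ is a Walrasian equilibrium. Otherwise, it reports failure.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each bidder privately perturbs its valuation as in Lemma~\ref{lem:perturb}. The bidders run \textsc{Swap-Auction}() with the perturbed valuations and the bound $M'$. If the output is an allocation $A$, they run \textsc{Find-Prices}($A$) with their original valuations. They repeat with fresh coins until this returns prices.

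The final output is always a Walrasian equilibrium. Each attempt succeeds with probability at least $3/8$. Since $\log(mnM')=O(L)$, each attempt takes $O(mL^7)$ expected rounds.
\end{proof}

\section{Algorithm for Theorem~\ref{thm:auction}}

We begin by stating the exchange lemma, which is the only property of the valuations that the auction needs besides the existence of an equilibrium.

\begin{definition}
A \emph{swap} is a triple $e=(u,v,o)$, where $u\neq v$ are in $V$ and $o$ is an integer with $|o|\leq3R$. Its \emph{error} at prices $y$ is $\ell_e(y)=y_u-y_v-o$.
\end{definition}

One can read $e$ as an offer to give up $u$ and take $v$, at a quoted price difference $o$. A swap takes $O(L)$ bits to describe.

\begin{lemma}[Exchange lemma]\label{lem:exchange}
There is $\alpha=O(L^2)$, with $\alpha\geq1$, for which the following holds. For every bidder $i$ and all bundles $B,D$, there are masses $p_e\geq0$ on the swaps such that:
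\begin{enumerate}
\item $\sum_ep_e\leq m$;
\item $\sum_ep_e\ell_e(y)$ differs from $y(B)-y(D)$ by a constant that does not depend on $y$;
\item $\sum_ep_e|\ell_e(y)|\leq\alpha\big(s_i(B,y)+s_i(D,y)\big)$ for every integer point $y\in Q$.
\end{enumerate}
\end{lemma}

We prove it in Sections~\ref{sec:ingredients} and~\ref{sec:exchange}. The masses depend only on $v_i$, $B$ and $D$, so bidder $i$ can compute them alone. We set $\eps=1/(5\alpha)$ and $\eta=\eps/(2C_0)$, where $C_0$ is the absolute constant of Lemma~\ref{lem:mgf} below.

\paragraph{Description of \textsc{Swap-Auction}().} The auction (Algorithm~\ref{alg:auction}) runs in phases whose lengths $\Lambda$ double. A phase starts from a public reference profile $B$. It is divided into $N$ very short \emph{ticks}, where $N=\poly(mnM)$ is fixed in Section~\ref{sec:phase}. Almost all ticks pass without a bid, and we will see that such ticks cost nothing. The public state is a convex function $P$ on $Q$, which defines a distribution $\mu$ on prices. The weight $w_e$ of a swap depends only on $\mu$ and $e$, so it does not have to be sent.

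\begin{algorithm}[ht]
\caption{\textsc{Swap-Auction}()}\label{alg:auction}
\begin{algorithmic}[1]
\State $B\gets(\emptyset,\dots,\emptyset)$ and $\Lambda\gets1/M$.
\While{$\Lambda\leq(mnM)^2$}
\State $B\gets\textsc{Phase}(B,\Lambda)$. Announce $B$, and double $\Lambda$.
\EndWhile
\State Output $B$.
\Procedure{Phase}{$B,\Lambda$}
\State $P\gets0$ and $\lambda\gets\Lambda/N$. Let $g(y)=y([m])-\sum_iy(B_i)$.
\For{$t=1,\dots,N$}
\State Let $\mu$ be the distribution on $Q$ with density proportional to $\exp(-P)$, and let $c$ be its mean.
\State For every swap $e$, let $w_e=\eta\big/\big(\E_\mu|\ell_e|+\frac1{n\Lambda}\big)$.
\For{each bidder $i$, privately and independently}
\State Let $D_i^t$ be the lexicographically first bundle that $i$ demands at $c$.
\State Let $p^i$ be the masses given by Lemma~\ref{lem:exchange} for $B_i$ and $D_i^t$.
\State Place at most one bid, choosing swap $e$ with probability $q^i_e=\lambda p^i_e/w_e$.
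\EndFor
\State Add $\lambda g$ to $P$. For each bid $e$ of this tick, add $\varphi_e=w_e(\ell_e+\eps|\ell_e|)$ to $P$.
\EndFor
\State Bidder $1$ announces a uniformly random $t\in[N]$. Return the profile $D^t$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

A single inequality, proved in Section~\ref{sec:phase}, controls both the progress of a phase and its number of bids.

\begin{lemma}\label{lem:phase}
There is an absolute constant $C\geq1$ for which the following holds. Fix a profile $B$ and $\Lambda\in[1/M,(mnM)^2]$. Let $B'$ be the output of \textsc{Phase}($B,\Lambda$), and let $T$ be the number of bids placed. For every fixed integer point $y\in Q$,
\[
\frac45\,\E\,s(B',y)+\frac{\eps\eta}{2\Lambda}\,\E\,T\;\leq\;\frac15\,s(B,y)+F(y)-\OPT+\frac{CmL}{\Lambda}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:auction}]
Let $y^*\in\{0,\dots,M\}^m$ be Walrasian prices, taken from the strict equilibrium if there is one. Let $B^h$ be the profile after $h$ phases, and let $\Lambda_h=2^h/M$. We claim that
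\begin{equation}\label{eq:decay}
\E\,s(B^h,y^*)\leq 5CmL/\Lambda_h .
\end{equation}
For $h=0$, the slack is $\sum_iF_i(y^*)\leq\OPT\leq mM$. For the induction step, we use Lemma~\ref{lem:phase} and $F(y^*)=\OPT$ to get
\[
\E\,s(B^{h+1},y^*)\leq\frac14\,\E\,s(B^h,y^*)+\frac{5CmL}{4\Lambda_h}\leq\frac{5CmL}{2\Lambda_h}=\frac{5CmL}{\Lambda_{h+1}}.
\]
At the end, $\Lambda_h>(mnM)^2\geq20CmL$, so the expected slack is at most $1/4$. In a strict equilibrium $(A,y^*)$, every profile other than $A$ has slack at least $1$. By Markov's inequality, the output is $A$ with probability at least $3/4$.

\medskip\noindent\textbf{Number of rounds:} There are $O(L)$ phases. By Lemma~\ref{lem:phase} and \eqref{eq:decay}, the expected number of bids in each is at most $4CmL/(\eps\eta)=O(mL^5)$.

We now show that each bid costs $O(L)$ rounds. Every bidder draws its coins for all ticks of the phase in advance. As long as nobody bids, $P$ evolves deterministically. So each bidder can compute the first future tick at which it would bid, assuming that nobody bids earlier. The minimum of these ticks is the next tick that contains a bid, and Observation~\ref{obs:min} finds it. Further calls to Observation~\ref{obs:min} list the pairs (bidder, swap) of that tick. This reproduces Algorithm~\ref{alg:auction} exactly, and uses $O((T+1)L)$ rounds in a phase with $T$ bids.

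It remains to count the cost of announcing $B^h$. We list the pairs $(i,j)$ with $j\in B_i^h$, at $O(L)$ rounds each. To bound their number, let $\bar y=(2M,\dots,2M)\in Q$. Then $F_i(\bar y)=0$, so $F(\bar y)=2mM$, $s(B^0,\bar y)=0$, and $s_i(S,\bar y)\geq M|S|$ for all $S$. Lemma~\ref{lem:phase} at $\bar y$, with $\Lambda_h\geq1/M$, gives
\[
\E\,s(B^{h+1},\bar y)\leq\frac14\,\E\,s(B^h,\bar y)+O(mML).
\]
Hence $\E\,s(B^h,\bar y)=O(mML)$ and $\E\sum_i|B_i^h|=O(mL)$ for all $h$. In total, a phase takes $O(mL^6)$ expected rounds, which proves the theorem.
\end{proof}

\section{Proof of Lemma~\ref{lem:phase}}\label{sec:phase}

We compare $P(y)$ with the potential
\[
\Phi(P)=-\ln\Big(\frac1{\mathrm{vol}(Q)}\int_Q\exp(-P(x))\,dx\Big).
\]
For a bounded function $f$, write $G(f)=-\ln\E_\mu\exp(-f)$. Adding $f$ to $P$ increases $\Phi$ by exactly $G(f)$. Also, $|G(f)-G(f')|\leq\sup_Q|f-f'|$. Since $P$ is convex, $\mu$ is log-concave, and we can use the following consequence of Borell's lemma.

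\begin{lemma}\label{lem:mgf}
There is an absolute constant $C_0\geq1$ for which the following holds. Let $\mu$ be log-concave, let $\ell$ be affine, and suppose that $|f|\leq2|\ell|$ and $0<\beta:=\E_\mu|\ell|\leq1/C_0$. Then $G(f)\geq\E_\mu f-C_0\beta^2$.
\end{lemma}
\begin{proof}
Affine functions of log-concave vectors have exponential tails \cite{Borell74}: for an absolute constant $C_1\geq1$, the variable $X=|\ell|/(C_1\beta)$ satisfies $\E\exp(X)\leq2$. Take $C_0=12C_1^2$. Then $|f|\leq2C_1\beta X\leq X/2$. Using $X^2\leq3\exp(X/2)$, we get
\[
G(f)\geq1-\E\exp(-f)\geq\E f-\tfrac12\E\big[f^2\exp(|f|)\big]\geq\E f-6C_1^2\beta^2\,\E\exp(X)\geq\E f-C_0\beta^2.\qedhere
\]
\end{proof}

\begin{claim}\label{clm:bid}
For every swap $e$, we have $G(\varphi_e)\geq w_e\ell_e(c)+\eps\eta/2-w_e/(n\Lambda)$.
\end{claim}
\begin{proof}
Let $\beta=w_e\E_\mu|\ell_e|=\eta-w_e/(n\Lambda)\leq\eta$. We have $|\varphi_e|\leq2|w_e\ell_e|$ and $\E_\mu\varphi_e=w_e\ell_e(c)+\eps\beta$. By Lemma~\ref{lem:mgf} and the choice of $\eta$,
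\[
G(\varphi_e)\geq w_e\ell_e(c)+\eps\beta-C_0\eta\beta=w_e\ell_e(c)+\eps\beta/2 .
\]
The claim follows by substituting the value of $\beta$.
\end{proof}

We now fix the number of ticks. We have $|\ell_e|\leq4R$ on $Q$, so both $w_e$ and $1/w_e$ are always at most $\poly(mnM)$. Hence there is a public number $Z=\poly(mnM)$, which does not depend on $N$, that always bounds each of
\[
n,\qquad\sup_Q|g|,\qquad\sup_Q|\varphi_e|,\qquad\sum_{i,e}p^i_e/w_e .
\]
Let $N=\lceil7Z^4\Lambda^2+Z\Lambda\rceil$. Then $\sum_{i,e}q_e^i\leq\lambda Z\leq1$, so the probabilities in Algorithm~\ref{alg:auction} are valid. Moreover, $7Z^4\lambda^2\leq1/N$.

\begin{claim}\label{clm:tick}
Condition on the history before a tick, and let $\delta$ be the function added to $P$ during this tick. Then $\E\,G(\delta)\geq\lambda g(c)+\sum_{i,e}q_e^i\,G(\varphi_e)-1/N$.
\end{claim}
\begin{proof}
Let $X=G(\delta)-\lambda g(c)-\sum G(\varphi_e)$, where the sum is over the bids that are placed. We must show that $\E X\geq-1/N$.

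If there is no bid, then $X\geq-\lambda^2Z^2$, because $\exp(-x)\leq1-x+x^2$ for $|x|\leq1$. There is exactly one bid with probability at most $\lambda Z$, and then $|X|\leq2\lambda Z$. Since the bidders act independently, there are two or more bids with probability at most $\lambda^2Z^2$, and then $|X|\leq2(\lambda Z+nZ)\leq4Z^2$. Altogether, $\E X\geq-7Z^4\lambda^2\geq-1/N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
Condition on the history before tick $t$, and let $\psi=g+\sum_{i,e}p^i_e\ell_e$. Recall that $q^i_ew_e=\lambda p^i_e$. By Claims~\ref{clm:bid} and~\ref{clm:tick}, and Lemma~\ref{lem:exchange}(a),
\[
\E\,G(\delta)\geq\lambda\psi(c)+\frac{\eps\eta}2\sum_{i,e}q^i_e-\frac{m+1}N .
\]
By Lemma~\ref{lem:exchange}(c) and $\eps\alpha=1/5$,
\[
\E\,\delta(y)=\lambda\psi(y)+\lambda\eps\sum_{i,e}p^i_e|\ell_e(y)|\leq\lambda\psi(y)+\frac\lambda5\big(s(B,y)+s(D^t,y)\big).
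\]
By Lemma~\ref{lem:exchange}(b) and \eqref{eq:lagrange}, the function $\psi$ differs from $F-s(D^t,\cdot)$ by a constant. Since $s(D^t,c)=0$ and $F(c)\geq\OPT$,
\[
\psi(c)-\psi(y)\geq\OPT-F(y)+s(D^t,y).
\]
We combine these three inequalities, take expectations, and sum over the $N$ ticks. Initially $\Phi(P)=P(y)=0$. The output $B'$ is a uniformly random $D^t$, and the expected number of bids in a tick is $\sum_{i,e}q^i_e$. So the final function $P$ satisfies
\begin{equation}\label{eq:sum}
\E\big[\Phi(P)-P(y)\big]\geq\Lambda\Big(\OPT-F(y)+\frac45\,\E\,s(B',y)-\frac15\,s(B,y)\Big)+\frac{\eps\eta}2\,\E\,T-(m+1).
\end{equation}

Finally, we bound the left side from above. We always have $\sup_Q|P|\leq K$, where $K=N(1+Z^2)=\poly(mnM)$. By convexity, $P\leq P(y)+2$ on the set $(1-1/K)y+Q/K$, which occupies a $K^{-m}$ fraction of $Q$. Therefore $\Phi(P)-P(y)\leq2+m\ln K=O(mL)$. Substituting this into \eqref{eq:sum} and dividing by $\Lambda$ proves the lemma.
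\end{proof}

\section{Ingredients for the Exchange Lemma}\label{sec:ingredients}

In this section we prove a version of the exchange lemma for set functions. Throughout, $W$ is a finite set with $|W|\geq2$, the function $h:2^W\to\R$ is submodular, and $a\in\Z^W$. We assume that
\begin{equation}\label{eq:setting}
h(\emptyset)=h(W)=0\qquad\text{and}\qquad|a(X)|\leq h(X)\quad\text{for all }X\subseteq W .
\end{equation}
In particular, $h\geq0$ and $a(W)=0$. A useful example comes from two bases $B$ and $D$ of a matroid with rank function $r$. There, $a=\one_B-\one_D$ and $h(X)=2r(X)-|B\cap X|-|D\cap X|$.

\subsection{Some Standard Ingredients}

The \emph{Lov\'asz extension} of $h$ is $H(z)=\int_\R h(\{w:z_w>\tau\})\,d\tau$ for $z\in\R^W$. It is convex and positively homogeneous, and hence subadditive \cite{Lovasz83}. The formula and \eqref{eq:setting} show directly that $H$ is submodular on $\R^W$, that $H(\one_X)=h(X)$, that $H(z+\one)=H(z)$, and that $H(z)\geq|a\cdot z|$.

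A \emph{flow for $a$} assigns a mass $p(w,w')\geq0$ to each ordered pair of distinct elements, so that the net outflow of every $w$ is $a_w$. For $X\subseteq W$, let $\cut_p(X)$ be the total mass of the pairs with exactly one element in $X$. For a partition $\mathcal P$ of $W$, let $\|a\|_{\mathcal P}=\sum_{U\in\mathcal P}|a(U)|$. This quantity does not decrease when $\mathcal P$ is refined.

\subsection{Atoms of Random Sets}

Each set of small value is nearly balanced with respect to $a$. We show that the atoms of many random sets are nearly balanced too, with a loss that is only linear in the number of sets.

\begin{lemma}\label{lem:atoms}
Let $S_1,S_2,\dots$ be independent and identically distributed subsets of $W$, and let $\gamma=\E\,h(S_1)$. Let $\mathcal P_t$ be the partition in which two elements share a part if none of $S_1,\dots,S_t$ separates them. Then $\E\|a\|_{\mathcal P_t}\leq36t\gamma$ for all $t\geq1$.
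\end{lemma}
\begin{proof}
Let $Y_j=\one_{S_1}+\dots+\one_{S_j}$ and $E_j=\E\,H(Y_j)$. By subadditivity, $0\leq E_j\leq j\gamma$. Thus $E_t-E_{2t}\leq t\gamma$, so there is $k\in\{t+1,\dots,2t\}$ with $E_{k-1}-E_k\leq\gamma$. For this $k$, define
\[
f(X)=H(Y_k+\one_X),\qquad\beta_j=f(S_j)+f(\overline{S_j})-2f(\emptyset)\quad(1\leq j\leq k),
\]
where the bar denotes the complement in $W$. The set function $f$ is nonnegative and submodular, and $f(\emptyset)=f(W)=H(Y_k)$. We have $f(S_j)\leq H(Y_k)+h(S_j)$. Also, $f(\overline{S_j})=H(Y_k-\one_{S_j})$, which has expectation $E_{k-1}$. Hence
\begin{equation}\label{eq:beta}
\E\,\beta_j\leq\gamma+E_{k-1}-E_k\leq2\gamma .
\end{equation}

Now fix $S_1,\dots,S_k$. The next two steps are Razborov's argument \cite{Razborov92}, applied to $f$. Let $\rho_j$ be the expected value of $f$ on a uniformly random union of parts of $\mathcal P_j$. In particular, $\rho_0=f(\emptyset)$.

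First, we bound $\rho_k$. Let $U$ and $U'$ be independent uniformly random unions of parts of $\mathcal P_{j-1}$, and let $S=S_j$. Then
\[
U''=(U\cap S)\cup(U'\cap\overline S)=(U\cup\overline S)\cap(U'\cup S)
\]
is a uniformly random union of parts of $\mathcal P_j$. The two sets in the first expression are disjoint, and the two sets in the second cover $W$. Applying submodularity to both expressions gives
\[
2f(U'')+2f(\emptyset)\leq f(U\cap S)+f(U'\cup S)+f(U'\cap\overline S)+f(U\cup\overline S).
\]
In expectation, we may replace $U'$ by $U$ in each term on the right. Submodularity then bounds the right side by $2\rho_{j-1}+f(S)+f(\overline S)$. So $\rho_j\leq\rho_{j-1}+\beta_j/2$, and
\begin{equation}\label{eq:rho}
\rho_k\leq H(Y_k)+\frac12\sum_{j\leq k}\beta_j .
\end{equation}

Second, we pass from a random union to an arbitrary union $X$ of parts of $\mathcal P_k$. Let $U$ be a uniformly random union of these parts, and let $U'=U\triangle\overline X$. Each of $U$, $U'$, $\overline U$ and $\overline{U'}$ is uniformly distributed, and $X=(U\cap U')\cup(\overline U\cap\overline{U'})$. A nonnegative submodular function is subadditive under both unions and intersections. Hence $f(X)\leq4\rho_k$.

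To finish, let $X$ be the union of the parts of $\mathcal P_k$ on which $a$ has positive sum. Since $a(W)=0$,
\[
\tfrac12\|a\|_{\mathcal P_k}=a(X)=a\cdot(Y_k+\one_X)-a\cdot Y_k\leq f(X)+H(Y_k)\leq4\rho_k+H(Y_k).
\]
We take the expectation over $S_1,\dots,S_k$. By \eqref{eq:beta} and \eqref{eq:rho}, $\E\,\rho_k\leq2k\gamma$. Therefore $\E\|a\|_{\mathcal P_t}\leq\E\|a\|_{\mathcal P_k}\leq18k\gamma\leq36t\gamma$.
\end{proof}

\subsection{Main Lemma for Set Functions}

\begin{lemma}\label{lem:flow}
Assume \eqref{eq:setting}, and let $J\geq1$ be an integer with $\|a\|_1\leq2^J$. Let $\kappa=\ln(4|W|^2)$ and $\alpha_0=144(2J+1)\kappa$. Then there is a flow $p$ for $a$ such that $\cut_p(X)\leq\alpha_0h(X)$ for all $X\subseteq W$. Moreover, $p$ can be chosen to use only pairs $(w,w')$ with $a_w>0>a_{w'}$.
\end{lemma}
\begin{proof}
The last statement follows from the first. We decompose the flow into paths and cycles, discard the cycles, and replace each path by the pair of its endpoints. This does not increase any cut.

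For the first statement, by Farkas' lemma it suffices to show the following. For all multipliers $\pi_X\geq0$, not all zero, some flow $p$ for $a$ satisfies
\begin{equation}\label{eq:dual}
\sum_X\pi_X\cut_p(X)\leq\alpha_0\gamma,\qquad\text{where }\gamma=\sum_X\pi_Xh(X).
\end{equation}
This statement is not affected by scaling $\pi$ or by changing $\pi_\emptyset$. So we may take $\pi$ to be a probability distribution, and we apply Lemma~\ref{lem:atoms} to samples from $\pi$. Let $d(w,w')$ be the probability that a sample separates $w$ and $w'$. The left side of \eqref{eq:dual} is the \emph{cost} $\sum p(w,w')\,d(w,w')$.

Suppose first that $\gamma=0$. Then $\|a\|_{\mathcal P_t}=0$ almost surely. For large $t$, with positive probability the first $t$ samples include every set in the support of $\pi$. We can then route $a$ inside the parts of $\mathcal P_t$, at cost $0$.

Now suppose that $\gamma>0$. By scaling $\pi$ down and placing the remaining probability on $\emptyset$, we may assume that $t_0=1/(144\gamma)$ is a positive integer. For $0\leq j\leq J$, let $t_j=2^jt_0$ and $\mathcal Q_j=\mathcal P_{t_j}$. Consider the following three events.
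\begin{enumerate}
\item $\|a\|_{\mathcal Q_0}=0$.
\item $\sum_{j=1}^J\|a\|_{\mathcal Q_j}/t_j\leq144J\gamma$.
\item For every $j$, any two elements $w,w'$ in the same part of $\mathcal Q_j$ satisfy $d(w,w')\leq\kappa/t_j$.
\end{enumerate}
By Lemma~\ref{lem:atoms} and Markov's inequality, each of (a) and (b) fails with probability at most $1/4$. For (a), we use that $\|a\|_{\mathcal Q_0}$ is an integer. For (c), fix a pair, and consider the first $j$ with $d(w,w')>\kappa/t_j$, if there is one. The pair lies in one part of $\mathcal Q_j$ with probability at most $\exp(-\kappa)$, and a pair that has been separated stays separated. So (c) fails with probability at most $1/4$. We fix an outcome in which all three events hold.

Choose a representative in each part of each $\mathcal Q_j$. We first move the signed amount $a_w$ from every $w$ to the representative of its part in $\mathcal Q_J$. By (c), this costs at most $2^J\kappa/t_J=144\kappa\gamma$. Next, for $j=J,\dots,1$, we move the amount $a(U)$ from the representative of each $U\in\mathcal Q_j$ to the representative of the part of $\mathcal Q_{j-1}$ that contains $U$. By (c), step $j$ costs at most $2\kappa\|a\|_{\mathcal Q_j}/t_j$. By (b), these steps cost at most $288J\kappa\gamma$ in total. By (a), nothing remains at the end. We have thus built a flow for $a$ of cost at most $\alpha_0\gamma$, which proves \eqref{eq:dual}.
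\end{proof}

\section{Proof of Lemma~\ref{lem:exchange}}\label{sec:exchange}

To apply Lemma~\ref{lem:flow} to a bidder, we encode a price vector as a set, using one element for each item and each price level. A flow between two such elements becomes a swap, and the difference between their levels determines the quote.

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
Let $\sigma(y)=s_i(B,y)+s_i(D,y)$. We extend $\sigma$ to $y\in\Z^V$ by evaluating it at $(y_1-y_0,\dots,y_m-y_0)$. Then $\sigma$ is nonnegative and invariant under adding multiples of $\one$. By Lemma~\ref{lem:gs}(c), it is submodular. Define $b\in\Z^V$ by $b_j=\one_B(j)-\one_D(j)$ for $j\in[m]$, and $b_0=|D|-|B|$. Then $b(V)=0$ and $\|b\|_1\leq2m$. The difference $s_i(B,y)-s_i(D,y)$ equals $b\cdot y$ plus a constant, and its absolute value is at most $\sigma(y)$. Hence
\begin{equation}\label{eq:twosided}
|b\cdot(y-y')|\leq\sigma(y)+\sigma(y')\qquad\text{for all }y,y'\in\Z^V .
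\end{equation}
Let $y^\circ$ minimize $\sigma$ over the integer points of $Q$, with $y^\circ_0=0$.

\medskip\noindent\textbf{The set function:} Let $W=V\times\{-R+1,\dots,R\}$ and $a_{(u,j)}=b_u$. For $z\in\{-R,\dots,R\}^V$, let $I(z)=\{(u,j)\in W:j\leq z_u\}$. The family $\mathcal I$ of these sets contains $\emptyset$ and $W$. It is closed under union and intersection, which correspond to $\vee$ and $\wedge$. Since $b(V)=0$, we have $a(I(z))=b\cdot z$. Define
\[
h_0(I(z))=\sigma(y^\circ+z)+\sigma(y^\circ),
\]
except that $h_0(\emptyset)=h_0(W)=0$. Lowering the values at $\emptyset$ and $W$ preserves submodularity, so $h_0$ is submodular on $\mathcal I$. By \eqref{eq:twosided}, $|a(I)|\leq h_0(I)$ for all $I\in\mathcal I$. For an arbitrary $X\subseteq W$, define
\[
h(X)=\min_{I\in\mathcal I}\Big(h_0(I)+\sum_{w\in X\triangle I}|a_w|\Big).
\]
The expression being minimized is jointly submodular in $(X,I)$, so $h$ is submodular. We have $h\leq h_0$ on $\mathcal I$, and $|a(X)|\leq h(X)$ by the triangle inequality. So \eqref{eq:setting} holds. Let $\hat p$ be the flow given by Lemma~\ref{lem:flow}. Both $|W|$ and $\|a\|_1$ are $O(mM)$, so we may take $\alpha_0=O(L^2)$ to depend only on $m$ and $M$.

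\medskip\noindent\textbf{The swaps:} For each pair $((u,j),(v,k))$ used by $\hat p$, we add mass $\hat p((u,j),(v,k))/(2R)$ to the swap
\[
e=\big(u,\;v,\;y^\circ_u-y^\circ_v+j-k\big).
\]
Here $b_u>0>b_v$, so $u\neq v$, and the quote has absolute value at most $3R$. The total mass is $\|a\|_1/(4R)=\|b\|_1/2\leq m$, which proves (a). Each $u\in V$ has $2R$ copies in $W$, and each copy has net outflow $b_u$. So the linear part of $\sum_ep_e\ell_e(y)$ is $b\cdot y=y(B)-y(D)$, which proves (b).

For (c), fix an integer point $y\in Q$, and let $z=y-y^\circ\in\{-R,\dots,R\}^V$. For $\tau\in\Z$, consider the set
\[
X_\tau=\{(u,j)\in W:j\leq z_u+\tau\}=I(z^\tau),\qquad\text{where }z^\tau=\big((z+\tau\one)\wedge R\one\big)\vee(-R\one).
\]
Since $\sigma$ is nonnegative, submodular, and invariant under adding multiples of $\one$, we have $\sigma(y^\circ+z^\tau)\leq\sigma(y)+2\sigma(y^\circ)$. By the choice of $y^\circ$, it follows that $h(X_\tau)\leq4\sigma(y)$. If $|\tau|\geq2R$, then $X_\tau$ is $\emptyset$ or $W$. Therefore
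\[
\sum_{\tau\in\Z}\cut_{\hat p}(X_\tau)\leq16R\,\alpha_0\,\sigma(y).
\]
An element $(u,j)$ lies in $X_\tau$ exactly when $\tau\geq j-z_u$. So the number of $\tau$ for which $X_\tau$ separates $(u,j)$ from $(v,k)$ is $|z_u-z_v-j+k|$. This equals $|\ell_e(y)|$ for the corresponding swap $e$. The left side of the last inequality is thus $2R\sum_ep_e|\ell_e(y)|$, and (c) holds with $\alpha=8\alpha_0$.
\end{proof}

\appendix
\section{Missing Proofs}\label{sec:missing}

\begin{proof}[Proof of Lemma~\ref{lem:perturb}]
The valuations $v_i'$ are gross substitutes by Lemma~\ref{lem:gs}(d), and the bound $M'$ is immediate. View an allocation as a subset of $[n]\times[m]$. Its total $r$-weight is at most $2nm^2$, so every allocation that is optimal for $v'$ is optimal for $v$.

The isolation lemma \cite{MVV87} says that if the elements of a $k$-element set receive independent uniform weights in $\{1,\dots,2k\}$, then any nonempty family of subsets has a unique heaviest member with probability at least $1/2$. We apply it to the family of allocations that are optimal for $v$. With probability at least $1/2$, the market $v'$ then has a unique optimal allocation $A$. Since all values are multiples of $2m$, every other allocation loses at least $2m$ in welfare.

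Define $\tilde v_i(S)=v_i'(S)+|S\triangle A_i|-|A_i|$. This adds an additive function with coefficients $\pm1$ to $v_i'$, whose marginal values are at least $2m$. So $\tilde v_i$ is a monotone, integer, gross substitutes valuation. Every allocation $A'$ satisfies $\sum_i|A_i'\triangle A_i|\leq2m$, so $A$ is still optimal for $\tilde v$. By Lemma~\ref{lem:gs}(a), there are integer prices $y^*\geq0$ such that, for all $i$ and $S$,
\[
v_i'(A_i)-y^*(A_i)\geq v_i'(S)-y^*(S)+|S\triangle A_i| .
\]
Taking $S=\emptyset$ shows that every price is at most $M'$. So $(A,y^*)$ is a strict equilibrium for $v'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prices}]
Let $\theta=1/(2m+2)$. The bidders maintain a public polytope $\mathcal K$, which is initially $[-1,M+1]^m$. If its volume drops below $\theta^m$, they report failure. Until then, they repeat the following step.

Let $c$ be the centroid of $\mathcal K$, with $c_0=0$. The $m+1$ fractional parts of the $c_j$ leave a gap of length at least $2\theta$ on the circle $\R/\Z$. So there is $\tau$ such that every $c_j-\tau$ has fractional part at most $1-2\theta$. Let $y_j=\lfloor c_j-\tau\rfloor-\lfloor-\tau\rfloor$. Then $y_0=0$, and
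\[
|(y_v-y_u)-(c_v-c_u)|\leq1-2\theta\qquad\text{for all }u,v\in V .
\]
Using Observation~\ref{obs:min}, the bidders look for a tuple $(i,u,v,b)$ such that $u\in A_i\cup\{0\}$, $v\in V\setminus A_i$, and
\[
b=v_i(A_i-u+v)-v_i(A_i)>y_v-y_u .
\]
If there is none, they output $y$. By Lemma~\ref{lem:gs}(b), $(A,y)$ is then a Walrasian equilibrium, so $A$ is optimal. Moreover $y\geq0$, since a bidder who does not hold an item of negative price would gain by adding it. If there is such a tuple, the bidders intersect $\mathcal K$ with the halfspace $\{x:x_v-x_u\geq b-\theta\}$, where $x_0=0$.

Since $y_v-y_u\leq b-1$, we have $c_v-c_u\leq b-2\theta$, so the halfspace excludes the centroid. By Gr\"unbaum's theorem \cite{Grunbaum60}, such a halfspace contains at most a $1-1/\mathrm e$ fraction of the volume of $\mathcal K$. Hence there are $O(mL)$ steps, each of which takes $O(L)$ rounds.

Finally, suppose that $A$ is optimal, and let $y^*$ be the prices given by Lemma~\ref{lem:gs}(a). Every reported tuple satisfies $y^*_v-y^*_u\geq b$. So $\mathcal K$ always contains the cube $y^*+[-\theta/2,\theta/2]^m$, which has volume $\theta^m$, and the protocol does not report failure.
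\end{proof}

\end{document}
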